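\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}

\begin{document}
\title{On eventual nontriviality of homotopy groups of spheres and finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply connected finite complex with non-trivial rational homology has only finitely many zero homotopy groups. In particular, this holds for every sphere $S^n$, $n\geq 2$.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{Serre}, J.-P. Serre proved that a simply connected finite complex with non-zero reduced mod $2$ homology has infinitely many non-zero homotopy groups. C. McGibbon and J. Neisendorfer \cite{MN} showed that, if the reduced mod $p$ homology is non-zero, then infinitely many of these groups contain $p$-torsion. Neither theorem says in which dimensions the non-zero groups occur.

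For the first four simply connected spheres the answer is complete:
$$
\pi_{n+N}(S^n)\neq 0,\qquad 2\leq n\leq 5,\ N\geq 0.
$$
This is due to E. Curtis \cite{Curtis} for $S^4$, to M. Mahowald \cite{Mahowald} and M. Mori \cite{Mori} for $S^5$, and to S. O. Ivanov, R. Mikhailov and J. Wu \cite{IMW} for $S^2$ and $S^3$. The last congruence class in the case of $S^3$ is also covered by B. Gray \cite{Gray}.

For $n\geq 6$ one has $\pi_{n+4}(S^n)=0$, so the most one can hope for is that the zero groups are finite in number. The results above rest on $v_1$-periodic families, and such families cannot prove this. For example, the $v_1$-periodic homotopy groups of $S^7$ vanish at all primes in the stems $N\equiv 4,5 \bmod 8$ (see \cite{Davis}). We prove the following two theorems.

\begin{theorem}\label{spheres}
There are constants $C,\gamma>0$ such that
$$
\pi_{n+N}(S^n)\neq 0\qquad\text{for all } n\geq 2,\ N\geq Cn^5.
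$$
More precisely, for every $N\geq C$ there is an element of $\pi_{3+N}(S^3)$ whose suspension in $\pi_{n+N}(S^n)$ has order at least $\exp(\gamma N^{1/5})$ for all $3\leq n\leq \gamma N^{1/5}$.
\end{theorem}

\begin{theorem}\label{complexes}
Let $X$ be a simply connected finite complex with $\tilde H_*(X;\mathbb Q)\neq 0$. For all sufficiently large $N$, the group $\pi_N(X)$ contains an element of finite order at least $\exp(\gamma N^{1/5})$, where $\gamma>0$ is a constant. In particular, only finitely many homotopy groups of $X$ are zero.
\end{theorem}

Theorem \ref{complexes} applies, for instance, to every closed simply connected manifold of positive dimension.

In the proof the prime depends on the stem. Given $N$, we take $p$ of size about $N^{1/5}$. Then $N$ has five digits in base $p$, and we need a family of elements with five independent parameters. On a generalized Moore spectrum $S/(p,v_1,v_2^\ell)$ we construct classes which correspond to the generators
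$$
v_2,\quad b_{1,0},\quad b_{2,0},\quad b_{1,2},\quad v_3^p
$$
of the May spectral sequence, and we project their monomials to the top cell. This is a variant of the Greek letter construction \cite{Smith,TodaV,MRW}. The exponents are small fractions of $p$, so no Adams--Novikov differential can hit the resulting elements. They desuspend far enough to be composed with two fixed classes on $S^3$. Finally, an exponential sum estimate gives many primes $p$ for which $N$ is one of the stems so obtained.

Since the primes grow with $N$, the method says nothing about a fixed prime. We do not prove the conjecture of \cite{IMW} that $\pi_N(S^3)$ has $2$-torsion for all $N>10$, and we do not treat rationally trivial complexes. The following statement would cover both questions in large dimensions.

\medskip
\noindent\textbf{Conjecture.} If $X$ is a simply connected finite complex with $\tilde H_*(X;\F)\neq0$, then $\pi_N(X)$ has $p$-torsion for all sufficiently large $N$.

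\section{May filtrations and Greek letter elements}

From now on $p$ is a prime larger than a suitable absolute constant, and
$$
q=2p-2,\qquad m=\lfloor p/1000\rfloor,\qquad \ell=\lfloor p/3\rfloor,\qquad \ell'=\lfloor 9p/10\rfloor .
$$
We write $\Ext(-)$ for $\Ext_{BP_*BP}(BP_*,-)$ and measure internal degrees in units of $q$. Thus $|v_i|=|t_i|=1+p+\dots+p^{i-1}$, and $\Ext^{s,t}$ lies in the stem $qt-s$. Put
$$
A=BP_*/(p,v_1),\qquad A_n=A/(v_2^n).
$$
Let $Y$ be the $(m-1)q$-skeleton of $BP$. The module $BP_*Y$ is free on generators $\kappa_i$ of degree $i$, $0\leq i<m$, with $\kappa_0=1$.

Let $\delta:\Ext(A_\ell)\to\Ext(A)$ be the connecting homomorphism, and let
$$D:\Ext(A)\to\Ext(BP_*/p)\to \Ext(BP_*)$$
be the composite of the next two. Then $\beta_i=D(v_2^i)$. In the cobar complex we put
$$
h_{i,j}=t_i^{p^j},\qquad b_{i,j}=\sum_{r=1}^{p-1}\frac1p\binom pr\, t_i^{rp^j}\big|\,t_i^{(p-r)p^j}.
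$$
The cochains $h_{1,j}$, $b_{1,j}$ are cocycles mod $p$, and $\beta_1=\pm b_{1,0}$ in $\Ext(A)$. We also put
$$
x=v_3^p\in\Ext^0(A_p),\qquad u=v_2^3b_{1,2}\in \Ext^2(A).
$$
A class $w\in\Ext^{2,(p+3)(p+1)}(A_{\ell'+1})$ with leading term $v_2^3b_{2,0}$ is constructed in lemma \ref{w}. The aim of this section is the following statement.

\begin{proposition}\label{algebra}
Let $a,b,i\geq0$ and $c,e,k\geq1$ be integers such that
$$a+b+c+e+k\leq p/4000,\qquad 0.71p\leq p-\ell+i\leq0.79p,$$
and let $y=\delta(v_2^iw^cu^ex^k)$. Then at least one of the classes
$$
\beta_1^{a+1}\beta_2^b\,D(v_2y),\qquad \beta_1^{a}\beta_2^{b+1}D(y)
$$
has non-zero image in $\Ext(BP_*Y\otimes A)$.
\end{proposition}

We work in internal degrees less than $p^4$. Modulo $(p,v_1,v_2^p)$ the structure maps are as follows \cite[\S4.3]{Ravenel}. The elements $v_2$ and $x$ are invariant, and
\begin{align*}
&\eta_R(v_3)=v_3+v_2t_1^{p^2},\qquad \eta_R(v_4)=v_4+v_3t_1^{p^3}+v_2t_2^{p^2}-xt_1,\\
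&\Delta(t_i)=\sum_{j}t_j\otimes t_{i-j}^{p^j}+T_i,\qquad T_1=T_2=0,\quad T_3=\pm v_2b_{1,1},\quad T_4=\pm v_3b_{1,2}+T'.
\end{align*}
Here $T'$ is a polynomial in $v_2$ and in the two copies of $t_1$ and $t_2^p$. Indeed, the derivative of the logarithm is $1$ modulo $(p,v_1)$, so the non-linear terms of the formal group law involve only $p$-th powers of the two variables. For degree reasons, the coaction on the $\kappa_i$ involves only $t_1$.

We use the May spectral sequence (compare \cite[\S\S3.2, 6.3]{Ravenel}) with several choices of filtration. Call $v_2,v_3,x,v_4$, the $t_i^{p^j}$ and the $\kappa_i$ \emph{letters}. Every basis element of the cobar complex of $A_n$ or $BP_*Y\otimes A_n$, $n\leq p$, is written uniquely in letters so that $v_3$ and the $t_i^{p^j}$ have exponents less than $p$ in each tensor factor. Give weights to the letters and extend additively. Suppose that
\begin{itemize}
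\item the weight of $z^p$ is at most $p$ times that of $z$, whenever both are letters;
\item all non-primitive terms in the coproduct or coaction of a letter have smaller weight than the letter.
\end{itemize}
Then the weight defines a multiplicative filtration of the cobar complex, which is finite in each bidegree. In the associated graded all letters are primitive. So the $E_1$-page has a basis of monomials
$$
v_2^rv_3^\alpha\mu,\qquad 0\leq r<n,\quad 0\leq\alpha<p,
$$
where $\mu$ is a monomial in exterior generators $h_{i,j}$ ($i+j\leq4$) and polynomial generators $x$, $v_4$, $b_{i,j}$ ($i+j\leq3$). In the case of $BP_*Y\otimes A_n$ the monomial $\mu$ also contains one $\kappa_i$. The weight of $b_{i,j}$ is $p$ times that of $h_{i,j}$.

The degree of each generator has base $p$ digits $0$ or $1$. We give $\kappa_i$ the digits $(i,0,0,0)$. The \emph{digits} $(d_0,d_1,d_2,d_3)$ of a monomial are the sums of the digits of its factors, taken without carrying.

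Here are the weights that we need. A dash marks a letter that does not occur in the degrees where that row is used.
\begin{center}\small
\setlength{\tabcolsep}{3pt}
\begin{tabular}{c|cccc|cccc|ccc|cc|c|c}
 &$v_2$&$v_3$&$x$&$v_4$&$t_1$&$t_1^p$&$t_1^{p^2}$&$t_1^{p^3}$&$t_2$&$t_2^p$&$t_2^{p^2}$&$t_3$&$t_3^p$&$t_4$&$\kappa_i$\\ \hline
$f$&$1$&$1$&$p$&$p$&$0$&$0$&$0$&$-1$&$1$&$0$&$0$&$1$&$0$&$p$&$0$\\
$g$&$0$&$1$&$0$&$2$&$0$&$0$&$0$&$0$&$2$&$2$&$2$&$4$&$4$&$0$&$2i$\\ \hline
$f'$&$3$&$4$&--&--&$0$&$0$&$0$&--&$1$&$2$&--&$4$&--&--&--\\
$f''$&$2p$&$2p+1$&--&--&$0$&$-1$&$-p$&$-p^2$&$0$&$0$&--&$p+1$&--&--&--
\end{tabular}
\end{center}
The formulas above show that the two conditions hold for $f'$, for $f''$, and for the pair $(f,g)$ ordered lexicographically. In particular, $f$ alone also defines a multiplicative filtration.

\begin{lemma}\label{w}
The cobar complex of $A_{\ell'+1}$ contains a cocycle $w$ such that $w-v_2^3b_{2,0}$ has $f$-weight less than $p+3$.
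\end{lemma}

\begin{proof}
Let $F$ be the subcomplex of $f$-weight less than $p+3$ in the internal degree $p^2+4p+3$. Since $t_2$ is primitive modulo lower $f$-weight, the coboundary of $v_2^3b_{2,0}$ lies in $F$. So it is enough to show that $H^3(F)=0$.

Filter $F$ by $f'$. The monomials in $E_1$ of cohomological degree $3$ have digits $(3,4,1,0)$. They are
\begin{gather*}
v_2v_3b_{1,0}h_{2,0},\qquad v_2^2h_{3,0}b_{1,0},\qquad v_2h_{3,0}h_{1,1}h_{2,0},\\
v_2^3h_{1,2}b_{1,0},\qquad v_2^2h_{1,2}h_{1,1}h_{2,0},\qquad v_2^3b_{1,1}h_{1,1},\qquad v_2^2h_{2,1}h_{1,0}h_{1,1}.
\end{gather*}
Up to sign, the first differential is given by $v_3\mapsto v_2h_{1,2}$, $h_{3,0}\mapsto v_2b_{1,1}$ and $h_{2,0}\mapsto h_{1,0}h_{1,1}$. It is injective on the span of the first row. The second row consists of the images of $v_2^2v_3b_{1,0}$, $v_2v_3h_{1,1}h_{2,0}$, $v_2^2h_{3,0}h_{1,1}$ and $v_2^2h_{2,1}h_{2,0}$.
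\end{proof}

Let $C$ be the cobar complex of $BP_*Y\otimes A_{\ell'}$, and let $G$ be its associated graded with respect to $f$. We call $(s,d)\in\Z\times\Z^4$ \emph{good} if
$$
0.7p\leq d_0\leq0.8p,\qquad s,\ |d_1-d_0|,\ |d_2|,\ |d_3|\leq m.
$$

\begin{lemma}\label{top}
Let $(s,d)$ be good, $t=\sum d_ip^i$ and $L=d_0+pd_2$.

{\rm(a)} Every class in $H^{s,t}(C)$ has a representative of $f$-weight at most $L$.

{\rm(b)} Let $z\in C^{s,t}$ be a cocycle of $f$-weight at most $L$. Suppose that its part of weight $L$ is a non-zero multiple of a product of the cochains $v_2$, $x$, $h_{1,1}$, $b_{1,0}$, $b_{1,2}$, $b_{2,0}$, in which $h_{1,1}$ occurs at most once. Then $z$ is not a coboundary.
\end{lemma}

\begin{proof}
Filter $G$ by $g$. The only first differential on the generators is $v_3\mapsto v_2h_{1,2}$.

Let $v_2^rv_3^\alpha\mu$ be a monomial of bidegree $(s,t)$. The digits of $\mu$ lie between $0$ and $4m$. Subtracting them from $d$ gives a vector $d'$ with
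$$
(r+\alpha)(1+p)+\alpha p^2=\sum d_i'p^i .
$$
Comparing digits, we find $\varepsilon\in\{0,1\}$ with
$$
r+\alpha=d_0'+\varepsilon p,\qquad d_1'=d_0'+\varepsilon,\qquad \alpha+\varepsilon=d_2'+d_3'p.
$$
Thus $\alpha$ is within $5m+1$ of $0$ or of $p$. Since $0\leq r<\ell'$, the exponent $r$ is within $5m+1$ of $d_0'$, and so $0<r<\ell'-1$.

Therefore $E_2^{s,t}$ has a basis consisting of the monomials which contain neither $v_3$ nor $h_{1,2}$, and those which contain
$$\rho=v_3^{p-1}h_{1,2}.$$
In the first case $d'=(r,r,0,0)$, and in the second case $d'=(r-1,r,0,1)$. Regard $\rho$ as a generator with digits $(-1,0,1,1)$. Then every basis monomial has digits exactly $d$.

The table shows that each generator, with digits $(n_0,n_1,n_2,n_3)$, has $f$-weight at most $n_0+pn_2$. Equality holds exactly for
\begin{equation}\label{extremal}
\kappa_0,\ v_2,\ x,\ \rho,\ h_{1,1},\ h_{2,0},\ b_{1,0},\ b_{1,2},\ b_{2,0},\ b_{3,0}.
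\end{equation}
So $H^{s,t}(G)$ vanishes in weights greater than $L$, which gives (a). In weight $L$, the page $E_2^{s,t}$ is spanned by monomials in the classes \eqref{extremal}.

We claim that these classes are permanent cycles in the spectral sequence for $G$. Apart from $\rho$ and $b_{3,0}$, the named cochains are cocycles of $G$. The class $\rho$ is the leading term of
$$\sum_{r=1}^{p-1}\frac1p\binom pr v_3^{p-r}v_2^{r-1}t_1^{rp^2},$$
whose coboundary is $\pm v_2^{p-1}b_{1,2}=0$. The class $b_{3,0}$ comes from the subcomplex generated by $v_2,t_1,t_2,t_3$. There a target of a differential would have cohomological degree $3$, digits $(0,1,1,1)$ and $f$-weight $p$. It would have to be $b_{2,0}h_{1,3}$, but this monomial has weight $p-1$. The claim follows.

All this applies to $(s-1,d)$ as well. Hence the monomial in (b) is not hit by a differential, and it is non-zero in $H^{s,t}(G)$. Since $H^{s-1,t}(G)$ vanishes in weights greater than $L$, the cocycle $z$ is not a coboundary.
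\end{proof}

For $y\in\Ext(A)$, put $\Theta(y)=D(v_2y)-v_2D(y)$, regarded as a class in $\Ext(A)$.

\begin{lemma}\label{theta}
{\rm(a)} In $\Ext(A)$ we have $\beta_2=2v_2\beta_1+k_0$, where $k_0$ has leading term $2h_{2,0}h_{1,1}$ and $h_{1,1}k_0=0$.

{\rm(b)} Suppose that the image of $y$ in $\Ext(A_{\ell'+1})$ is $h_{1,3}z+h_{1,0}z'$. Then
$$\Theta(y)\equiv\pm h_{1,1}b_{1,2}z$$
in $\Ext(A_{\ell'})$, modulo the ideal $(h_{1,0},h_{1,3})$.
\end{lemma}

\begin{proof}
Let $\m=(p,v_1)$. Lift a cocycle $y$ to the cobar complex of $BP_*$ and write $dy=py_0+v_1y_1$. Since $dv_1=pt_1$ and $d^2=0$, we have $dy_1=py_2$, and $y_2$ represents $D(y)$.

Write $dv_2=v_1\phi+p\psi$, where $\phi\equiv t_1^p$ and $\psi\equiv t_2$ modulo $\m$. Then $(v_2y)_1=\phi|y+v_2y_1$. Taking the coboundary and using $\phi|v_1y_1=(v_1+pt_1)\phi|y_1$, we get
$$
(v_2y)_2=v_2y_2+(d\phi/p)|y-\phi|y_0+(\psi-t_1\phi)|y_1.
$$
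This means that $\Theta(y)=\beta_1y+\Psi\nabla y$. Here $\nabla:\Ext(A)\to\Ext(\m/\m^2)$ is the connecting homomorphism, and $\Psi:\Ext(\m/\m^2)\to\Ext(A)$ is the map of right $\Ext(A)$-modules induced by
$$
py_0+v_1y_1\longmapsto -t_1^p|y_0+(t_2-t_1^{p+1})|y_1.
$$

For $y=v_2$ this gives the formula in (a), with $k_0=\Psi\nabla v_2$. The class $h_{1,1}k_0$ comes from the cohomology of the Hopf algebra $\F[t_1,t_2]$. It is zero because the $E_1$-page for this Hopf algebra has no monomials in bidegree $(3,3p+1)$.

The map $\nabla$ is a derivation. Since $d(v_2^{\ell'+1})\in v_2^{\ell'}\m+\m^2$, it induces a derivation $\Ext(A_{\ell'+1})\to\Ext(\m/\m^2\otimes A_{\ell'})$. Finally, $\nabla h_{1,0}=0$ and $\nabla h_{1,3}=\pm p\,b_{1,2}$. This gives (b).
\end{proof}

\begin{proof}[Proof of proposition \ref{algebra}]
The connecting homomorphism $\partial$ of the square-zero extension $A_{2\ell'+2}\to A_{\ell'+1}$ is a derivation of $\Ext(A_{\ell'+1})$. Modulo $v_2^{\ell'+1}$ we have
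$$y=v_2^{\ell'+1-\ell+i}\,\partial(w^cu^ex^k),\qquad \partial u=0,\qquad \partial x=v_2^{p-\ell'-1}h_{1,3}.$$
The class $\partial w$ has cohomological degree $3$, and its internal degree is a multiple of $p+1$ less than $p^2$. The only monomials in this bidegree are $h_{1,0}b_{1,0}$ and $h_{1,0}h_{1,1}h_{2,0}$, multiplied by powers of $v_2$. So $\partial w$ is a combination of multiples of $h_{1,0}\beta_1$ and $h_{1,0}k_0$. Therefore
$$
y=h_{1,3}z+h_{1,0}z',\qquad z=k\,v_2^{p-\ell+i}x^{k-1}w^cu^e,
$$
for some $z'\in\Ext(A_{\ell'+1})$.

Suppose that both classes in the proposition have zero image. Then so does $\beta_1^{a+1}\beta_2^{b+1}\Theta(y)$. By lemma \ref{theta}, its image in $H^*(C)$ is
\begin{equation}\label{main}
\pm2^{b+1}k\;h_{1,1}\,b_{1,0}^{a+b+2}\,b_{1,2}\,v_2^{p-\ell+i+b+1}x^{k-1}w^cu^e+h_{1,0}z_1+h_{1,3}z_2
\end{equation}
for some classes $z_1,z_2$. By lemma \ref{w}, the part of highest $f$-weight of the first summand is a non-zero multiple of
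$$
h_{1,1}\,b_{1,0}^{a+b+2}\,b_{1,2}^{e+1}\,b_{2,0}^c\,x^{k-1}v_2^{p-\ell+i+b+1+3c+3e}.
$$
Let $s$ and $d$ be the cohomological degree and the digits of this monomial. Its weight is $L=d_0+pd_2$.

By the hypotheses, $(s,d)$ is good, and so are $(s-1,d-(1,0,0,0))$ and $(s-1,d-(0,0,0,1))$. By lemma \ref{top}(a), the classes $z_1$ and $z_2$ have representatives of weights at most $L-1$ and $L$. Since $f(t_1)=0$ and $f(t_1^{p^3})=-1$, the last two summands of \eqref{main} have weight less than $L$. So \eqref{main} is non-zero by lemma \ref{top}(b), a contradiction.
\end{proof}

\section{Generalized Moore spectra and permanent cycles}

Let $V(1)$ be the Smith--Toda complex with its self-map $v_2$ \cite{Smith,TodaV}. Let $M_n$ be the cofibre of $v_2^n$, so that $BP_*M_n=A_n$, and put $M=M_\ell$. The top cell of $M$ has dimension $\ell(p+1)q+q+3$. The projection $\pi$ of $M$ onto this cell induces $\pm D\delta$ on Adams--Novikov $E_2$-pages.

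\begin{proposition}\label{survival}
There is a pairing $M\wedge M\to M$ which induces the product of $\Ext(A_\ell)$. The classes
$$\beta_2\beta_1^{20}w,\qquad \beta_2\beta_1^{20}u,\qquad\beta_2\beta_1^{20}x$$
are permanent cycles in the Adams--Novikov spectral sequence for $M$.
\end{proposition}

We use two results of H. Toda. The class $v_3$ is a permanent cycle for $M_1=V(2)$ \cite{TodaV}, and
\begin{equation}\label{toda}
\beta_2\beta_1^p=0\quad\text{in }\pi_*^S
\end{equation}
(see \cite{TodaAlg} and \cite[\S4.4]{Ravenel}).

It is convenient to work with $BP$-synthetic spectra \cite{Pst}, \cite[Appendix A]{BHS}, graded by stem and filtration, so that $\tau\in\pi_{0,-1}$. We recall the facts that we need. For a finite $p$-local spectrum $K$, the object $\nu K$ is $\tau$-complete. The group $\pi_{n,s}(\nu K/\tau)$ is the Adams--Novikov $E_2$-term in stem $n$ and filtration $s$, and the $\tau$-Bockstein spectral sequence is the Adams--Novikov spectral sequence. Maps between finite modules over $\nu S/\tau$, and their tensor products, are computed in the derived category of comodules. The functor $\nu$ preserves cofibre sequences which are short exact in $BP$-homology.

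In particular, $\nu M_n$ has eight cells, with filtrations between $-3$ and $0$. For all the spectra below, the $E_2$-page is concentrated in the bidegrees with $n+s\equiv0\bmod q$. So only the differentials $d_{q+1},d_{2q+1},\dots$ can be non-zero.

\begin{lemma}\label{vanishing}
Let $n\leq\ell$.

{\rm(a)} $\Ext^s(A_n)=0$ for $s\geq2p-20$ in the stems less than $\frac32p^3$.

{\rm(b)} The cone of multiplication by $b_{1,0}$ on the cobar complex of $A_n$ has no cohomology for $s>2p+20$ in the stems at most $q(p^3+2p^2)$.
\end{lemma}

\begin{proof}
Since $s\leq t$, a stem is at least $(q-1)t$. So $t<p^4$, and we can use the weights $(f,g)$. There are ten exterior generators, and every $b_{i,j}$ has degree at least $p$. Hence $t\geq(s-10)p/2$, which gives (a). The $E_1$-page for the cone is spanned by the monomials without $b_{1,0}$. For these $t\geq(s-10)p^2/2$, which gives (b).
\end{proof}

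\begin{lemma}\label{ring}
The product of $A_\ell$ lifts to a map $\nu M\otimes\nu M\to\nu M$. The class $x$ is a permanent cycle for $M_2$.
\end{lemma}

\begin{proof}
The obstructions to lifting the product from $\nu M/\tau$ lie in groups built from $\Ext^s(A_\ell)$ with $s\geq q-5$, in stems at most $2\dim M<\frac32p^3$. They vanish by lemma \ref{vanishing}(a).

For the second statement we use S. Oka's derivation argument \cite{Oka}. As above, $\nu M_1$ has a product. Again by lemma \ref{vanishing}(a), the identities saying that this product is associative and commutative, and that the connecting map $\partial$ of $M_2\to M_1$ is a derivation, can be checked modulo $\tau$. There they hold, because $A_2\to A_1$ is a square-zero extension of commutative algebras.

Hence $\partial(v_3^p)=pv_3^{p-1}\partial v_3=0$ in $\pi_{*,*}\nu M_1$, and $v_3^p$ lifts to $\nu M_2$. Its reduction in $A_2$ is $x$, since $A_1$ is zero in degree $|x|-|v_2|$.
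\end{proof}

\begin{lemma}\label{first}
In the spectral sequence for $M$, the differential $d_{q+1}$ vanishes on $w$, on $\beta_1^{20}u$ and on $x$.
\end{lemma}

\begin{proof}
\emph{The class $w$.} The target has bidegree $(2p+1,p^2+4p+4)$. A monomial in this bidegree cannot contain a generator of degree at least $p^2$. Reducing the degree modulo $p+1$, we see that the only monomial is $v_2^3b_{1,0}^ph_{2,0}$. For the weights $f'$ it supports the differential $h_{2,0}\mapsto h_{1,0}h_{1,1}$. So the target group is zero.

\emph{The class $u$.} In the cohomology of $\F[t_1,t_2]$ we have $h_{1,0}h_{1,1}=0$. Applying the Steenrod operations $\beta P^0$ and then $\beta P^1$ gives
$$b_{1,0}h_{1,2}=\pm h_{1,1}b_{1,1},\qquad b_{1,0}^pb_{1,2}=\pm b_{1,1}^{p+1}.$$
By the formula for $\Delta(t_3)$, the class $v_2b_{1,1}$ also comes from the cohomology of $\F[t_1,t_2]$. Its cube has internal degree $3$ modulo $p$, while all monomials for this Hopf algebra have degree $0$, $1$ or $2$ modulo $p$. So $(v_2b_{1,1})^3=0$, and hence $\beta_1^pu=0$. It follows that $\beta_1^p\,d_{q+1}u=0$. By lemma \ref{vanishing}(b), multiplication by $\beta_1$ is injective on the groups containing $\beta_1^i\,d_{q+1}u$ for $20\leq i<p$. So $\beta_1^{20}d_{q+1}u=0$.

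\emph{The class $x$.} By lemma \ref{ring}, the class $d_{q+1}x$ comes from
$$\Ext^{2p-1,t}(v_2^2A_\ell),\qquad t=p^3+p^2+p+1.$$
We show that this group is zero, using the weights $f''$.

Consider a monomial in this bidegree. The exponent $r$ of $v_2$ satisfies $2\leq r<\ell$. The digit $d_0$ is congruent to $1$ modulo $p$ and is at least $2$, so $d_0=p+1$. Then the exponent of $v_3$ exceeds $p/2$, and no generator of degree at least $p^3$ occurs. Thus the monomial is
$$
v_2^rv_3^\alpha\, b_{1,0}^a\,b_{1,1}^b\,b_{2,0}^c\,\epsilon,\qquad a+b+c=p-1-\sigma,
$$
where $\epsilon$ is a product of $2\sigma+1$ exterior generators with digits $(\epsilon_0,\epsilon_1,\epsilon_2,0)$. We have
$$d_0=r+\alpha+\epsilon_0,\qquad d_1=2p+\epsilon_1-\epsilon_0-\sigma-b,\qquad d_2=\alpha+b+c+\epsilon_2.$$
Since $b<p/2+2$, the equation $d_0+d_1p+d_2p^2=t$ forces $d_1=2p$ and $d_2=p-1$. That is,
\begin{equation}\label{br}
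b=\epsilon_1-\epsilon_0-\sigma,\qquad r=2-\epsilon_0+b+c+\epsilon_2.
\end{equation}
In particular $c\leq\ell$ and $a>0$.

The cochain $b_{2,0}$ can be corrected by terms of lower weight so that its coboundary is $\pm(b_{1,0}|h_{1,2}-h_{1,1}|b_{1,1})$; see \cite[\S4.3]{Ravenel}. So the only differentials on the generators which lower $f''$ by at most $p$ are, up to sign,
$$
h_{2,0}\mapsto h_{1,0}h_{1,1},\qquad h_{3,0}\mapsto v_2b_{1,1},\qquad b_{2,0}\mapsto b_{1,0}h_{1,2}.
$$
They lower the weight by $1$, $1$ and $p$, and they act on separate tensor factors. The homology of the first has the basis
\begin{equation}\label{H}
1,\ h_{1,0},\ h_{1,1},\ h_{1,0}h_{2,0},\ h_{1,1}h_{2,0},\ h_{1,0}h_{1,1}h_{2,0}.
\end{equation}
These are permanent cycles, represented by $1$, $h_{1,0}$, $h_{1,1}$ and non-zero multiples of $\langle h_{1,0},h_{1,0},h_{1,1}\rangle$, $k_0$ and $h_{1,0}k_0$. The homology of the second has the basis $v_2^r$, $v_2^2b_{1,1}^b$, $v_2^{\ell-1}b_{1,1}^bh_{3,0}$. The coboundaries of these cochains lower the weight by more than $p$.

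After the third differential, only monomials with $c=0$ and without $h_{1,2}$ remain in our bidegree. By \eqref{br} they have $r<\ell-1$, so they do not contain $h_{3,0}$. Hence $\epsilon$ is a monomial from \eqref{H}, possibly multiplied by $h_{2,1}$. The condition $b\geq0$ leaves $\epsilon=h_{1,1}$, $h_{2,1}$ and $h_{1,1}h_{2,0}h_{2,1}$. In each case \eqref{br} gives $b=1$ and $r\geq3$, so the monomial is killed by the second differential.
\end{proof}

\begin{proof}[Proof of proposition \ref{survival}]
The pairing is given by lemma \ref{ring}. Let $z$ be one of $\beta_1^{20}w$, $\beta_1^{20}u$, $\beta_1^{20}x$, and let $n$ and $s\geq40$ be its stem and filtration. By lemma \ref{first}, the class $z$ lifts to $\nu M/\tau^{2q}$. Let
$$\theta\in\pi_{n-1,\,s+2q+1}\,\nu M$$
be the boundary of this lift. The boundary of its reduction to $\nu M/\tau^q$ is $\tau^q\theta$.

By lemma \ref{vanishing}(b) and $\tau$-completeness, $\pi_{n',s'}(\nu M/\beta_1)=0$ for $n'\leq n$ and $s'>2p+20$. Since $s+2q+1\geq4p+37$, we can divide $\theta$ by $\beta_1$ at least $p$ times. Write $\theta=\beta_1^p\theta'$.

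The element $\tau^q\beta_2\beta_1^p\in\pi_{*,4}\,\nu S$ is $\tau$-power torsion by \eqref{toda}. It is therefore zero, because no differential can hit filtration $4$ or lower. Hence $\beta_2\tau^q\theta=0$, and $\beta_2z$ lifts to $\nu M$.
\end{proof}

Choose elements $\bar w,\bar u,\bar x\in\pi_*M$ which represent the three classes of proposition \ref{survival}. We regard them also as self-maps of $M$, by means of the pairing. Consider integers satisfying
\begin{equation}\label{region}
e,k>0,\qquad 4(e+k)<c,\qquad 40c<a<10^{-4}p,\qquad 0.24p<J<0.26p,
\end{equation}
and put
\begin{equation}\label{R}
R=(e+k)p^4+(c-e)p^3+(a-J)p^2-(a+c+k)p+(J-a-c-e).
\end{equation}

\begin{proposition}\label{stable}
There is an element $\Gamma\in\pi^S_{2R-q-3}$ with non-zero image in $\pi_*(V(1)\wedge Y)$, which has the form
$$
\Gamma=\beta_1^{a_0}\circ\beta\circ\pi\circ\bar w^c\circ z .
$$
Here $a_0>13c$, the element $\beta$ is $\beta_1$ or $\beta_2$, and $z\in\pi_*M$ has stem less than $3(e+k)p^4$.
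\end{proposition}

\begin{proof}
Put $b=c+e+k$, $a_0=a-1-21b$ and $i=\ell-J-1-4c-4e-k$. Consider the two choices
$$
(\beta,z)=(\beta_1,\ v_2^{i+1}\bar u^e\bar x^k),\qquad(\beta,z)=(\beta_2,\ v_2^i\bar u^e\bar x^k).
$$
The stem of $\beta_2$ is the sum of the stems of $\beta_1$ and $v_2$. So in both cases the stem of $\Gamma$ is
$$
a(pq-2)-J(p+1)q+c\big((p^2+p)q-2\big)+e(p^3q-2)+k(p^3+p^2+p)q-q-3,
$$
which equals $2R-q-3$.

Up to sign, the two elements are represented by the two classes of proposition \ref{algebra}, with $a_0+20b$ in place of $a$. The hypotheses of that proposition follow from \eqref{region}. So one of the classes is non-zero in the $E_2$-page for $V(1)\wedge Y$. Its filtration is less than $q+1$, so no differential hits it.
\end{proof}

\section{Proof of theorem \ref{spheres}}

Spaces are localized at $p$ in this section. We need the following classical results.

\medskip\noindent(1) \cite[Chapter XIII]{TodaBook}. The element $\beta_1$ desuspends to $S^{2p-1}$, and $\alpha_1\beta_1\neq0$ stably. If $y\in\pi_i(S^{2p-1})$ has order $p$, then a non-zero multiple of $\Sigma^2y$ is the Hopf invariant $H_p$ of an element of $\pi_{i+2}(S^3)$. The last fact is also recalled in \cite[\S3]{IMW}.

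\medskip\noindent(2) \cite{CMT,Kuhn}. Let $B_n$ be the $p$-th Snaith summand of $\Omega^{2n}S^{2n+1}$. It has one cell in each of the dimensions $iq$ and $iq+1$, $1\leq i\leq n$, and $B_1=S^q\cup_pe^{q+1}$. The James--Hopf maps
$$j_n:\Omega^{2n}S^{2n+1}\to QB_n$$
are compatible with the double suspensions and with the inclusions $B_n\subset B_{n+1}$. Up to a unit, the composite of $j_1$ with the projection to $QS^{q+1}$ is the stabilization of $\Omega H_p$. By the Kahn--Priddy theorem (see \cite{CCMT}), the limit $j_\infty:QS^1\to QB_\infty$ is injective on $\pi_i$ for $i>1$.

\medskip\noindent(3) \cite{Goodwillie}. The Goodwillie tower of the identity has $P_1K=QK$, and its layers are $\Omega^\infty(\partial_k\wedge K^{\wedge k})_{h\Sigma_k}$ for certain finite spectra $\partial_k$. If $K$ is $(n-1)$-connected, $n\geq2$, then $K\to P_kK$ is $((k+1)(n-1)+1)$-connected.

\medskip\noindent(4) \cite[Theorem 2.9]{GK}. Write $\mathbf e(y)=\exp(2\pi\sqrt{-1}\,y)$. If $|\varphi^{(r)}|\asymp FH^{-r}$ for $1\leq r\leq13$ on an interval $I\subset(H,2H]$, then
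$$
\sum_{n\in I}\mathbf e(\varphi(n))\ll H(FH^{-13})^{1/8190}+HF^{-1}.
$$

\medskip
The next lemma is the usual weight argument with a degree map.

\begin{lemma}\label{desuspend}
Let $K$ be an $(n-1)$-connected suspension, $n\geq3$. Let $T$ be a finite complex which is a triple suspension, with $\dim T\leq p(n-1)$. Then every stable map $\phi:T\to K$ is represented by a map of spaces.
\end{lemma}

\begin{proof}
Write $T=\Sigma T'$, and let $F$ be the fibre of $K\to QK$. The obstruction is a class $\partial\phi\in[T',F]$. By (3), this group has a finite natural filtration whose quotients are subquotients of the groups $\{T',(\partial_k\wedge K^{\wedge k})_{h\Sigma_k}\}$, $2\leq k\leq p-1$.

Let $\omega$ be a primitive root modulo $p$, and let $\omega_*$ be induced by the degree $\omega$ map of $K$. For $k<p$, the spectrum $(\partial_k\wedge K^{\wedge k})_{h\Sigma_k}$ is a natural retract of $\partial_k\wedge K^{\wedge k}$, so $\omega_*$ acts on it as $\omega^k$. Hence $\prod_{k=2}^{p-1}(\omega_*-\omega^k)$ annihilates $[T',F]$. On the other hand, $\omega_*\partial\phi=\omega\,\partial\phi$. Each $\omega-\omega^k$ is a $p$-local unit, so $\partial\phi=0$.
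\end{proof}

\begin{proposition}\label{unstable}
Let $R$ be given by \eqref{region} and \eqref{R}, and let $N=2R-4$ or $N=2R-3$. Then $\pi_{3+N}(S^3)$ contains a $p$-primary element whose suspension in $\pi_{2m+1+N}(S^{2m+1})$ is non-zero.
\end{proposition}

\begin{proof}
Write $N=2R-4+\varepsilon$ and put $n_0=q+2(pq-2)$. We first define elements $\xi_\varepsilon\in\pi_{n_0+\varepsilon}(\Omega^2S^3)$ for $\varepsilon=0,1$.

By (1) and (2), the element $\alpha_1\circ\beta_1$ on $S^3$ has non-zero image under $j_1$. This image lies in $\pi^S_{q+pq-2}(B_1)$, which is generated by $\beta_1$ on the bottom cell. Let $\xi_0$ be the composite of this element with a further $\beta_1$. Up to a unit, $j_1\xi_0$ is $\beta_1^2$ on the bottom cell.

The element $\beta_1\circ\beta_1$ on $S^{2p-1}$ has order $p$, because its second factor is in the stable range. By (1) and (2) there is an element $\xi_1$ such that, up to a unit, $j_1\xi_1$ projects to $\beta_1^2$ on the top cell of $B_1$.

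Next we desuspend the element of proposition \ref{stable}. By lemma \ref{desuspend}, applied to one factor at a time, $\beta_1^{a_0-2}\beta$ is represented by a map $S^{n_1}\to S^{n_0+\varepsilon}$, where $n_1>a_0p^2>13cp^2$. The stem $|\bar w|$ lies between $\frac32p^3$ and $3p^3$, and $\dim M<p^3$. Let $K$ be the suspension of $M$ whose top cell has dimension $n_1+c|\bar w|$. Its bottom cell has dimension $n_2>cp^3$. By the Freudenthal theorem we may take $K$ to be a space, and a triple suspension. We have
$$
n_1+3cp^3\leq p(n_1-1),\qquad n_2+3(e+k)p^4\leq p(n_2-1).
$$
So lemma \ref{desuspend} represents $\pi\circ\bar w^c$ by a map $K\to S^{n_1}$, and $z$ by a map from a sphere to $K$. The composite is a map $\Gamma':S^{N+1}\to S^{n_0+\varepsilon}$ such that $\beta_1^2\Gamma'=\Gamma$ stably. The required element will be
$$\xi_\varepsilon\circ\Gamma'\in\pi_{N+1}(\Omega^2S^3).$$

Put $Z=V(1)\wedge Y$. The map $Z\to V(1)\wedge BP$ is an isomorphism on homotopy groups in degrees at most $mq-2$. So $\pi_0Z=\F$ and $\pi_iZ=0$ for $0<i\leq mq-2$. Since $\dim B_m=mq+1$, we get
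$$\{B_n,\Sigma^{q+\varepsilon}Z\}=H^{q+\varepsilon}(B_n;\F)=\F,\qquad 1\leq n\leq m.$$
Let $\phi_\varepsilon:B_m\to\Sigma^{q+\varepsilon}Z$ be a generator. Up to a unit, $\phi_0$ restricts to the unit of $Z$ on the bottom cell. Similarly, $\phi_1$ restricts on $B_1$ to the projection onto the top cell followed by the unit of $Z$.

By (2), the map $\phi_\varepsilon j_m$ sends the suspension of $\xi_\varepsilon\circ\Gamma'$ to a unit multiple of the image of $\beta_1^2\Gamma'=\Gamma$ in $\pi_*Z$. This image is non-zero by proposition \ref{stable}.
\end{proof}

It remains to choose the prime. A result like the next lemma, for two coordinates and in a much wider range, is \cite[Proposition 1.13]{MRSTT}, where it is noted that more coordinates can be treated. We include a proof of the case that we need.

\begin{lemma}\label{primes}
Fix $\lambda>0$ and $1<\lambda'\leq2$, and let $P=\lambda R^{1/5}$. As $R\to\infty$, the points $(R/p,R/p^2,R/p^3,R/p^4)$, for primes $p\in(P,\lambda'P]$, become equidistributed in $(\mathbb R/2\Z)^4$.
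\end{lemma}

\begin{proof}
Fix a non-zero $h\in\Z^4$ and put $\varphi(y)=\frac R2\sum_{i=1}^4h_iy^{-i}$. By Weyl's criterion and partial summation, it is enough to prove that
$$\sum_{n\in I}\Lambda(n)\mathbf e(\varphi(n))\ll P^{1-\eta}$$
for some $\eta>0$ and all intervals $I\subset(P,2P]$. Let $i$ be the least index with $h_i\neq0$, and put $F=RP^{-i}$. Then $P\ll F\ll P^4$. The remaining terms of $\varphi$ are smaller by a factor $O(1/P)$.

We apply Vaughan's identity with both parameters equal to $P^{1/3}$ (see \cite[Chapter 13]{IK}). Up to logarithmic factors, it reduces the problem to sums of two types.

In a sum of the first type, we fix $d\ll P^{2/3}$ and sum $\mathbf e(\varphi(dn))$ over an interval with $n\asymp H=P/d$. The $r$-th derivative of the phase has size $FH^{-r}$, and $P\ll F\ll H^{12}$. So (4) saves a power of $P$.

A sum of the second type is a bilinear form in $\mathbf e(\varphi(dn))$ with $d\asymp H'$, $n\asymp H$, $HH'\asymp P$ and $P^{1/3}\ll H,H'\ll P^{2/3}$. The Cauchy--Schwarz inequality leads to the sums of $\mathbf e(\varphi(dn)-\varphi(d'n))$ over $n$. The terms with $d=d'$ form a proportion $O(P^{-1/3})$ of the total. For $d\neq d'$, the $r$-th derivative of the phase has size $F'H^{-r}$, where $F'=F|d-d'|/H'$. Since $P^{1/3}\ll F'\ll H^{12}$, the estimate (4) again saves a power of $P$.
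\end{proof}

\begin{proof}[Proof of theorem \ref{spheres}]
Let $N$ be large, and write $N=2R-4$ or $N=2R-3$. Denote the coefficients of $1,p,\dots,p^4$ in \eqref{R} by $r_0,\dots,r_4$. They determine the five parameters by
\begin{gather*}
2c=r_3-r_0-r_2,\qquad 2e=-r_0-r_2-r_3,\\
k=r_4-e,\qquad a=-r_1-c-k,\qquad J=a-r_2.
\end{gather*}
Integers $r_i$ give integral parameters exactly when $r_0+r_2+r_3$ is even. The inequalities \eqref{region} say that $(r_0,\dots,r_4)/p$ lies in a fixed non-empty open subset of $(-\frac12,\frac12)^4\times(0,\infty)$. Choose open intervals $I_0,\dots,I_4$ such that the closure of their product lies in this subset.

Suppose that a prime $p$ satisfies $R/p^5\in I_4$ and
$$
R/p^i=n_i+\theta_i,\qquad n_i\in\Z,\quad\theta_i\in I_{i-1}\qquad(1\leq i\leq4),
$$
where $n_1\equiv R\bmod2$ and $n_2,n_3,n_4$ are even. Put $n_0=R$, $\theta_0=0$, and
$$
r_i=n_i-pn_{i+1}=p\theta_{i+1}-\theta_i\quad(0\leq i\leq3),\qquad r_4=n_4.
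$$
Then $R=\sum r_ip^i$, and each $r_i/p$ is within $1/p$ of $I_i$. Moreover,
$$r_0+r_2+r_3\equiv R+n_1+n_2+n_4\equiv0\mod2.$$
So $R$ has the form \eqref{R} with parameters satisfying \eqref{region}, and proposition \ref{unstable} applies to $p$.

The conditions on $R/p,\dots,R/p^4$ define an open box in $(\mathbb R/2\Z)^4$ which depends only on the parity of $R$. By lemma \ref{primes} and the prime number theorem, they hold for $\gg N^{1/5}/\log N$ primes, all of size $p\asymp N^{1/5}$. We have therefore proved the following for a constant $\gamma>0$ and all large $N$.

\medskip\noindent$(*)$ \emph{There is a set $\mathcal P_N$ of primes, each at least $\gamma N^{1/5}$ and with product at least $\exp(\gamma N^{1/5})$, with the following property. For each $p\in\mathcal P_N$, some $p$-primary element of $\pi_{3+N}(S^3)$ has non-zero suspension in $\pi_{n+N}(S^n)$ for all $3\leq n\leq\gamma N^{1/5}$.}

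\medskip\noindent The sum of these elements over $p\in\mathcal P_N$ has the required order. The case $n=2$ follows from the Hopf fibration.
\end{proof}

\section{Proof of theorem \ref{complexes}}

We use the standard fact that an odd sphere splits off $X$ or $\Omega X$ at large primes (compare \cite{MW}), and we recall its proof.

First we reduce to the case where $\pi_2(X)$ is finite. If it is infinite, choose a class in $H^2(X;\Z)$ which maps $\pi_2(X)$ onto $\Z$, and replace $X$ by the total space of the corresponding circle bundle. This is again a simply connected finite complex, up to homotopy. It has the same homotopy groups in dimensions greater than $2$, and its $\pi_2$ has smaller rank. By the Gysin sequence, its reduced rational homology is still non-zero. Repeating this step gives the reduction.

Let $d\geq3$ be the least dimension with $\tilde H_d(X;\mathbb Q)\neq0$. By the rational Hurewicz theorem, there are a map $\iota:S^d\to X$ and a class $\chi\in H^d(X;\Z)$ with $\iota^*\chi\neq0$.

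Suppose that $d$ is odd. The fibre of $S^d\to K(\Z,d)$ has finite homotopy groups, and $X$ is finite. So, for all large $p$, the class $\chi$ lifts to a map $X\to S^d_{(p)}$. Its composite with $\iota$ has degree $\iota^*\chi$, which is a unit for large $p$. Thus $S^d$ is a $p$-local retract of $X$.

Suppose that $d=2r\geq4$. The Chern classes give a rational equivalence $BU(r)\to\prod_{i=1}^rK(\Z,2i)$. In the same way, $(0,\dots,0,\chi)$ lifts to a map $X\to BU(r)_{(p)}$ for all large $p$. The composite
$$
S^{d-1}\longrightarrow\Omega X\longrightarrow U(r)_{(p)}\longrightarrow S^{d-1}_{(p)}
$$
has degree $\pm\iota^*\chi$. Thus $S^{d-1}$ is a $p$-local retract of $\Omega X$.

In both cases there is an odd $n\geq3$ such that, for all large $p$ and all $N>0$, the group $\pi_{n+N}(S^n)_{(p)}$ is a direct summand of $\pi_{d+N}(X)_{(p)}$. For large $N$, the statement $(*)$ shows that $\pi_{d+N}(X)$ has an element of order $p$ for every $p\in\mathcal P_N$. The sum of these elements has order at least $\exp(\gamma N^{1/5})$. Decreasing $\gamma$ slightly to absorb the shift by $d$, we obtain theorem \ref{complexes}.\ \ $\Box$

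\end{document}
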